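# The $C^r$ closing lemma and spectral decomposition for multi-singular hyperbolic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove closing and connecting lemmas for multi-singular hyperbolic chain classes in every dimension and every $C^r$ topology, $1\le r\le\infty$. We deduce that the chain recurrent set of a $C^r$-generic multi-singular hyperbolic flow is a finite union of singularities and homoclinic classes. For $r=1$ this is the generic finiteness conjecture for star flows. We also disprove the conjecture in its unrestricted form, by constructing a $C^\infty$ star flow with infinitely many chain classes.

## 1. Introduction

Let $M$ be a closed manifold and $\mathfrak X^r$ its space of $C^r$ vector fields. A field is a *star flow* if all singularities and periodic orbits of all $C^1$-nearby fields are hyperbolic. "Class" means chain recurrence class. A class is *isolated* if some neighbourhood of it meets no other class.

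Zhu, Gan and Wen [ZGW] conjectured that (generic) star flows have finitely many classes. Pacifico, Yang and Yang [PYY1] conjectured moreover that generically every nontrivial class is a homoclinic class.

The hyperbolic structure behind star flows was found by Bonatti and da Luz [BdL]. We use the formulation in [CLYZ, PYYZ]. Write $\varphi_\tau$ for the flow of $X$, and $\Psi_\tau$ for the linear Poincaré flow on $\mathcal N=TM/\mathbb RX$ over the regular points. A compact invariant set $\Lambda$ is *multi-singular hyperbolic* if the following hold.

* **(H1)** There is a dominated splitting $\mathcal N^s\oplus\mathcal N^u$, of dimensions $s$ and $u$, over the regular points of $\Lambda$.
* **(H2)** $\mathcal N^s$ is uniformly exponentially contracted, and $\mathcal N^u$ expanded, along orbit segments in $\Lambda$ whose two ends lie outside a fixed compact isolating neighbourhood of the singularities.
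* **(H3)** Each singularity $\sigma\in\Lambda$ is *Lorenz-like* or *reversed*. Lorenz-like means that $T_\sigma M=E^{ss}\oplus E^c\oplus E^{uu}$, with dimensions $s,1,u$; the eigenvalue on $E^c$ is $-\lambda<0$; the real parts are $<-\lambda$ on $E^{ss}$ and $>\lambda$ on $E^{uu}$; and $W^{ss}(\sigma)\cap\Lambda=\{\sigma\}$. Reversed means Lorenz-like for $-X$, with $s$ and $u$ exchanged.

This covers Lorenz attractors, sectional hyperbolic classes of saddle type, and classes containing singularities of different indices.

Let $\mathcal M^r$ be the set of $C^r$ fields each of whose classes is a hyperbolic singularity or is multi-singular hyperbolic. We use three facts from [BdL, CLYZ]:

* Multi-singular hyperbolicity persists for nearby classes of $C^1$-nearby fields.
* Without singularities it is uniform hyperbolicity.
* $\mathcal M^1$ is an open and dense subset of the star flows.

### Previous results

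In dimension three the $C^1$-generic problem is solved; see Morales–Pacifico [MP] and Gan–Yang [GY].

In any dimension, building on [SGW], Pacifico, Yang and Yang [PYY1] proved a dichotomy for $C^1$-generic star flows. A nontrivial class is either isolated and contains a periodic orbit, or is a zero-entropy aperiodic class that is sectional hyperbolic for $X$ or $-X$. They proved an ergodic version of the finiteness conjecture in [PYY2].

A recent preprint of Rego and Vivas [RV] states that, in dimension at least four, a $C^1$-generic nontrivial sectional hyperbolic class is a homoclinic loop, a union of saddle connections, or robustly a homoclinic class. The first two cases are not Kupka–Smale, so this statement and [PYY1] would give the $C^1$-generic conjecture.

These works rely on $C^1$ perturbation lemmas. For $r\ge2$, the closest result I know is the connecting lemma of Shi, Tian and Wang [STW] for three-dimensional geometric Lorenz attractors.

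### New results

Fix $1\le r\le\infty$. Let $C$ be a multi-singular hyperbolic class of $X\in\mathfrak X^r$ that is not reduced to a singularity.

The *sides* of a Lorenz-like singularity are the two components of $W^s(\sigma)\setminus W^{ss}(\sigma)$. A *target* is either the stable manifold of a periodic orbit in $C$, or a side, meeting $C$, of a Lorenz-like singularity of $C$. An *origin* is a target for $-X$.

**Theorem A (closing and connecting).** Each of the following can be achieved by an arbitrarily $C^r$-small perturbation of $X$.

1. A periodic orbit passes arbitrarily close to a given regular point of $C$.
2. The continuations of a given origin and a given target intersect.

The perturbation has the form $\sum_\sigma t_\sigma Z_\sigma$, with one fixed $C^\infty$ field $Z_\sigma$ for each singularity of $C$, and $t\to0$.

**Theorem B (spectral decomposition).** For generic $X\in\mathfrak X^r$, every multi-singular hyperbolic class not reduced to a singularity is an isolated homoclinic class. Consequently:

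1. For generic $X\in\mathcal M^r$, the chain recurrent set is a finite disjoint union of singularities and homoclinic classes.
2. On an open and dense subset of $\mathcal M^r$, the number of classes is finite and locally constant, and every class is a singularity or contains a periodic orbit.

Taking $r=1$, both statements hold in the space of star flows.

**Theorem C.** Some closed three-manifold carries a field in $\mathcal M^\infty$, hence a star flow, with infinitely many classes.

The new results are Theorems A and B for $2\le r\le\infty$, and Theorem C. For $r=1$ we obtain a proof of the generic conjectures that uses neither [RV], [PYY1], nor any $C^1$ connecting lemma.

### Method

We take two ideas from Gan and Yang [GY].

The first is that a generic singular class persists under perturbation. To find a periodic orbit in it, one shows that otherwise the unstable manifold of a singularity could be made to escape.

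The second is to choose an extremal configuration of singular connections, and to use the fact that orbits arriving on one side of a Lorenz-like singularity leave on one side of its unstable manifold.

Their implementation relies on one-dimensional return maps and the $C^1$ connecting lemma. We replace both by a contracting system of Shilnikov-type cross maps, in which each singularity has one parameter acting almost as a translation.

Classes without singularities are hyperbolic basic sets, for which everything is classical. In Sections 2–5 we assume that $C$ contains a singularity.

## 2. Passing a singularity

Let $\sigma\in C$ be Lorenz-like and put $A=DX(\sigma)$. Choose adapted Euclidean norms, straighten the $C^1$ invariant manifolds [HPS], and rescale. For any $\varepsilon_0>0$ this gives $C^1$ coordinates $(x,z,w)\in\mathbb R^s\times\mathbb R\times\mathbb R^u$ on a large ball such that:

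* $W^s_{loc}=\{w=0\}$ and $W^u_{loc}=\{x=0,z=0\}$, and the centre-unstable manifold $\{x=0\}$ is locally invariant;
* $\|D\varphi_\tau-e^{\tau A}\|\le\varepsilon_0$ for $|\tau|\le1$, and $|X(p)-Ap|\le\varepsilon_0|p|$;
* $C\cap\{w=0\}\subset\{|x|\le|z|\}$.

The last property holds because a compact fundamental domain of $C\cap W^s(\sigma)\setminus\{\sigma\}$ misses $W^{ss}(\sigma)$, so its iterates become uniformly tangent to $E^c$.

Fix $\varepsilon_0$ small and let
$$B_\sigma=\{|x|\le2,\ |z|\le1,\ |w|\le1\}.$$
We call the faces $z=\zeta$, $\zeta=\pm1$, the *side gates*. They correspond to the two sides of $\sigma$. We call the face $|w|=1$ the *height gate*, and on it we write $w=\theta\in S^{u-1}$.

**Lemma 1.** There are $h_*,K,\nu>0$ with the following property. For $\zeta=\pm1$, $|x|<2$, $\theta\in S^{u-1}$ and $0<h\le h_*$, exactly one orbit segment in $B_\sigma$ joins a point $(x,\zeta,w)$ to a point $(x',\zeta h,\theta)$. Every sufficiently long passage from a side gate is of this form.

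The map $(x,\theta,h)\mapsto(w,x')$ is $C^1$. It and its derivative tend uniformly to zero as $h\to0$, and
$$\|\partial w/\partial(\theta,h)\|+\|\partial x'/\partial x\|\le Kh^\nu .$$

We call $h$ the *height* of the passage.

*Proof.* Since $\{x=z=0\}$ is invariant, for $|\tau|\le1$ the $(x,z)$-components of $\varphi_\tau(p)$ and $e^{\tau A}p$ differ by at most $\varepsilon_0|(x,z)|$. An orbit starting on $z=\zeta$ therefore keeps the sign of $z$, and satisfies $|x|\le2\zeta z$ at integer times. Similarly, $|w|$ grows exponentially. Thus a passage of duration $\tau$ satisfies
$$K^{-1}e^{-K\tau}\le h\le Ke^{-\tau/K},\tag{1}$$
and $w,x'\to0$ as $\tau\to\infty$.

For small $\varepsilon_0$, the usual cone estimates give two facts.

* Forward in time, subspaces that are graphs of bounded slope over the $(z,w)$-space converge exponentially to one another. Areas of two-planes in them grow exponentially, by (H3).
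* Backward in time, vectors near the $x$-space stay near it and grow exponentially. Graphs of bounded slope over the $(x,z)$-space converge exponentially to one another.

Let $\Pi$ be the passage map. At both ends of a passage, $X$ has size of order one and is uniformly transverse to the gate.

At the entrance, the span of $X$ and the $w$-space is a graph of bounded slope over the $(z,w)$-space. For $v=(0,0,\delta w)$, area growth gives $|D\Pi v|\ge K^{-1}e^{\eta\tau}|v|$, with $\eta>0$. The last part of a long passage follows $W^u_{loc}$, along which $\{\delta x=0\}$ is invariant. By the convergence of graphs and the uniform continuity of $D\varphi_1$, the $x$-component of $D\Pi v$ is $o(|D\Pi v|)$ as $\tau\to\infty$.

For $v'=(\delta x',0,0)$ at the exit, the backward estimate gives $|D\Pi^{-1}v'|\ge K^{-1}e^{\eta\tau}|v'|$. Here we use that at the entrance $X$ makes a definite angle with the $x$-space. The first part of the passage follows $W^s_{loc}$, along which $\{\delta w=0\}$ is invariant and contains $X$. So the $w$-component of $D\Pi^{-1}v'$ is $o(|D\Pi^{-1}v'|)$.

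These two families span the tangent space of the graph of $\Pi$. That space is therefore given by
$$\begin{aligned}\delta w&=o(1)\,\delta x+O(e^{-\eta\tau})\,(\delta\theta,\delta h),\\ \delta x'&=O(e^{-\eta\tau})\,\delta x+o(1)\,(\delta\theta,\delta h).\end{aligned}\tag{2}$$

The graph transform, applied to the disc $\{x=\text{const},\,z=\zeta\}$, shows that $(x,\theta,\tau)$ are global $C^1$ coordinates on long passages. By (2), $(x,\theta,h)$ are local coordinates, so $\partial h/\partial\tau\ne0$. By (1), $h$ decreases strictly to zero as $\tau$ grows. This gives existence and uniqueness. The estimates follow from (1) and (2). ∎

**Lemma 2.** At regular points of $C\cap W^s_{loc}$ we have $\mathcal N^s=\{\delta w=0\}/\mathbb RX$. At regular points of $C\cap W^u_{loc}$ we have $\mathcal N^u=\{\delta x=0\}/\mathbb RX$.

*Proof.* Vectors in $E=\{\delta w=0\}/\mathbb RX$ decay forward in time, and all other vectors grow. If $E\neq\mathcal N^s$, equality of dimensions gives a vector in $\mathcal N^s\setminus E$ and one in $E\setminus\mathcal N^s$. This contradicts domination.

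The second claim is proved in the same way backward in time. Vectors with $\delta x\ne0$ then grow exponentially faster than those with $\delta x=0$. ∎

For a reversed singularity, apply this section to $-X$. Its height gate is then an entrance and its side gates are exits. Take the boxes $B_\sigma$ pairwise disjoint.

## 3. A contracting model

Put $\kappa=1/100$. We use Euclidean norms on $\mathbb R^s$ and $\mathbb R^u$, and maximum norms on their product and on the parameter space. Constants $R,T_0,T_*$ will be fixed in Proposition 3. Put $T_1=2T_0+T_*$.

### Stations and steps

On the gates of a Lorenz-like singularity use the coordinates
$$(a,b)=(x/R,\ Rw)\ \text{ at the entrance},\qquad (a,b)=(Rx,\ (z,\theta)/R)\ \text{ at the exit}.$$
For a reversed singularity, use those of $-X$ with $a$ and $b$ exchanged. From now on, $z$ and $h$ on height gates are measured in these rescaled units.

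A *singular step* is either a passage of an orbit of $C$ through a box lasting at least $T_*$, or a *broken passage*. A broken passage is a pair of points, one in $C\cap W^s_{loc}(\sigma)\cap\partial B_\sigma$ and one in $C\cap W^u_{loc}(\sigma)\cap\partial B_\sigma$. Its height is zero.

For large $T_*$, every singular step joins an entrance gate to an exit gate, has $|x|\le3/2$ at the side gate, and has ends close to those of a broken passage.

A *station* is a point of $C$ together with a transverse section and a chart $(a,b)$ centred at the point. There are three kinds.

* *Entrance* and *exit* stations are the ends of singular steps. They carry the translated gate coordinates, with an exponential chart for $\theta$.
* *Ordinary* stations are points $P\in C\setminus\bigcup\operatorname{int}B_\sigma$, with the chart $\exp_P(a+b)$, where $a\in\mathcal N^s(P)$, $b\in\mathcal N^u(P)$, and $\mathcal N$ is identified with $X^\perp$.

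The orthonormal frames used in these charts are part of the data.

A *regular step* is an orbit segment in $C$ of duration at most $T_1$, from an ordinary or exit station to an ordinary or entrance station. If both ends are ordinary, its duration must be at least $T_0$. Stations and steps form compact spaces, and the height of a singular step is continuous.

A *$\delta$-itinerary* is a sequence of stations $P_j$ and steps $e_j$ such that the ends of $e_j$ have the same kinds as $P_j,P_{j+1}$ and are $\delta$-close to them. It is *exact* if $\delta=0$. Steps adjacent to a singular step are regular.

### The perturbation

Let $\sigma$ be Lorenz-like. Let $O$ be its height gate and $S=O\cap W^u_{loc}(\sigma)$. We take $Z_\sigma$ supported in the open flow box $\varphi_{(-1,0)}(O')$, where $O'$ is a thin neighbourhood of $S$ in $O$. For a reversed singularity we make the same construction for $-X$ and change the sign. Put
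$$X_t=X+\sum_\sigma t_\sigma Z_\sigma .$$

The passage map of $X_t$ is $g_t\circ\Pi$, where $g_t$ is a diffeomorphism of $O$, jointly $C^1$ in the point and in $t_\sigma$, and $g_0=\mathrm{id}$. The vector $V(p)=\partial_{t_\sigma}g_t(p)|_{t=0}$ is the projection to $TO$, along $X$, of
$$\int_0^1D\varphi_\tau\, Z_\sigma(\varphi_{-\tau}p)\,d\tau .$$

Transport $-\partial_z$ backward along the flow, multiply by cutoff functions, and approximate uniformly by a smooth field. This gives a $C^\infty$ field $Z_\sigma$ with
$$|V|\le3/2\ \text{ everywhere},\qquad |V+\partial_z|\le\kappa/4\ \text{ near }S.\tag{3}$$

Take $O'$ so thin that any orbit meeting the support spends more than $T_1$ in the interior of the box. Regular steps then avoid the supports. We may also make the supports avoid any two given periodic orbits.

**Convention.** For $X_t$, the charts on a height gate are composed with $g_t$. In these charts, passages through the boxes do not depend on $t$.

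### Cross maps

Given an itinerary, let $v_j=(a_j,b_j)$ denote a point in the chart at $P_j$. For a singular step $e_j$ with side $\zeta_j$, define $h_j=\zeta_jz$. Here $z$ is the uncentred $z$-coordinate of whichever of $v_j,v_{j+1}$ lies on the height gate. We allow $h_j\le0$. Its value at $v=0$ is the *reference height*.

**Proposition 3.** One can choose $R,T_0,T_*$, the fields $Z_\sigma$, and $\rho,\delta_0,t_0>0$ so that the following holds. To each step of a $\delta$-itinerary with $\delta\le\delta_0$, and each $|t|\le t_0$, there corresponds an equation
$$(b_j,a_{j+1})=G_j(a_j,b_{j+1},t),\qquad |v_j|,|v_{j+1}|\le\rho,\tag{$E_j$}$$
with these properties.

**(G1)** We have $|G_j(y,t)-G_j(y',t')|\le\kappa|y-y'|+2|t-t'|$. Also $G_j(0,0)\to0$ uniformly as $\delta\to0$, and $G_j(0,0)=0$ if $P_j,P_{j+1}$ are the ends of $e_j$.

**(G2)** For a regular step, $(E_j)$ says that the holonomy of $X_t$ along $e_j$ sends $v_j$ to $v_{j+1}$. Suppose one of its stations lies on the height gate of $\sigma$, with $|z|\le\rho$ at its centre. The $z$-coordinate there is an output of $G_j$, and its increments satisfy
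$$|\Delta z-\Delta t_\sigma|\le\kappa(|\Delta y|+|\Delta t|).$$

**(G3)** For a singular step, $G_j$ is independent of $t$, and $h_j$ is determined by its input. If $h_j>0$, then $(E_j)$ says that a passage of $X_t$ joins $v_j$ to $v_{j+1}$.

Let $G_j^0$ be the constant output corresponding to $w=0$ at the side gate and $x=0$ at the height gate. Then
$$|G_j-G_j^0|\le\kappa\max(h_j,0).$$
In particular, solutions with $h_j=0$ are broken passages of $X_t$. For two inputs with heights at most $2^{-m}$,
$$|\Delta b_j|\le\kappa|\Delta a_j|+K2^{-\nu m}|\Delta b_{j+1}|.\tag{4}$$

A $\kappa$-Lipschitz map satisfying (G3) is also defined for any entrance station and any exit station of the same box.

*Proof.* Every regular orbit leaves the isolating neighbourhood in (H2) in some time direction. By compactness, (H2) therefore holds, with a uniform multiplicative constant, for all segments with ends in $C\setminus\bigcup\operatorname{int}B_\sigma$. On this compact set the splitting is continuous and its angles are bounded below.

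Consider the linearised holonomy of a regular step of duration $\tau$, first with $R=1$. Suppose that $\mathcal N^u$ is the $b$-space at its start, and that $\mathcal N^s$ is the $a$-space at its end. Its cross form is
$$b=L_1a+L_2b',\qquad a'=L_3a+L_4b' .$$
Here $L_1,L_4$ are uniformly bounded and $\|L_2\|,\|L_3\|\le Ke^{-\eta\tau}$. Moreover, $L_1=0$ at an ordinary start and $L_4=0$ at an ordinary end.

Rescaling a gate at the start divides $L_1$ by $R^2$ and $L_2,L_3$ by $R$. Rescaling a gate at the end divides $L_4$ by $R^2$ and $L_2,L_3$ by $R$. So for large $R$ and $T_0$, the cross form has norm less than $\kappa/16$ in every case. This choice does not depend on $T_*$.

The supposed alignments are exact at ordinary stations. By Lemma 2 they hold at gates up to an error tending to zero as $T_*\to\infty$. For large $T_*$, every regular step thus has a linear cross form of norm at most $\kappa/8$.

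For singular steps, use the map of Lemma 1, extended by zero to $h\le0$. Increase $T_*$ until this map is $\kappa$-Lipschitz, in the rescaled coordinates, on a neighbourhood of the range of heights that occur. We may assume these heights are below $1/2$. This gives (G3). For a reversed singularity, (4) comes from the bound on $\partial x'/\partial x$.

Now choose the fields $Z_\sigma$. On a regular step, $t$ enters only through the charts at its ends. Let $V,V'$ be the corresponding vectors in (3), set to zero if the end is not on a height gate. At $t=0$,
$$\partial_tG\cdot\delta t=D_yG\,(V_a\,\delta t_\sigma,\ V_b'\,\delta t_{\sigma'})-(V_b\,\delta t_\sigma,\ V_a'\,\delta t_{\sigma'}).$$
By (3), the infinitesimal forms of (G1) and (G2) hold with strict margins. For (G2), note that a station on a height gate with small $|z|$ is close to $S$, by Lemma 1. The implicit function theorem and compactness of the space of steps now provide $\rho,\delta_0,t_0$. ∎

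Extend each $G_j$ to all inputs by radial retraction onto the $\rho$-balls. Solutions have their geometric meaning as long as $|v_j|\le\rho$, which will always be the case. Such a solution with all heights positive is an orbit of $X_t$.

**Lemma 4.** Consider equations $(E_j)$ with $\kappa$-Lipschitz maps, indexed by $\mathbb Z$ or $\mathbb Z/n$. Suppose a bounded sequence $v$ satisfies them up to bounded errors $\mathrm{err}_j$. Then there is a unique bounded solution $v^*$, and
$$|v_i^*-v_i|\le3\sup_j2^{-|i-j|}\,\mathrm{err}_j .$$

*Proof.* Every coordinate is the output of exactly one equation. The system therefore defines a $\kappa$-contraction in the supremum norm. Fix $i$ and put $m=\sup_k2^{-|i-k|}|v_k^*-v_k|$. The equations give
$$m\le2\kappa m+2\sup_j2^{-|i-j|}\,\mathrm{err}_j ,$$
which proves the estimate. ∎

In particular, solutions of one system at two parameters differ by at most $6|\Delta t|$. At any station as in (G2), they consequently satisfy
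$$|\Delta z-\Delta t_\sigma|\le|\Delta t|/10.\tag{5}$$

### Coding

An *$\varepsilon'$-curve* is a piecewise $C^1$ curve $\gamma$ in the $\varepsilon'$-neighbourhood of $C$, of duration at least $T_0$, with $|\dot\gamma-X(\gamma)|\le\varepsilon'$. It may be closed or infinite. If it has an initial point, that point must be $\varepsilon'$-close to an ordinary or exit station. If it has a final point, that point must be $\varepsilon'$-close to an ordinary or entrance station. Since $C$ is internally chain transitive, such curves join any two stations of these kinds.

**Lemma 5.** For every $\delta>0$ and all sufficiently small $\varepsilon'$, each $\varepsilon'$-curve can be cut into pieces following a $\delta$-itinerary with the prescribed end stations.

If the curve is an orbit of $X_t$ with $t$ small, its crossings form a solution with $|v_j|\le\delta$ and positive heights. The same holds for orbits concatenated through singularities, with height zero at each concatenation. For an $X$-orbit in $C$ whose finite ends are stations, the itinerary can be taken exact.

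*Proof.* Mark all visits to boxes that last at least $T_*$. In the remaining stretches, every time interval of length $T_*$ contains a point outside the boxes. So a stretch longer than $T_1$ can be cut at such points into pieces with durations in $[T_0,T_1]$.

As $\varepsilon'\to0$, any sequence of marked visits has a subsequence converging to a singular step, which is broken if the durations diverge. Any sequence of the other pieces has a subsequence converging to a regular step. This proves the first claim, after matching frames. The other claims follow from the construction and from (G2) and (G3). ∎

## 4. Proof of Theorem A

Fix a small $\varepsilon>0$ with $20\varepsilon\le\rho$ and $2\varepsilon\le t_0$. We use $\delta$-itineraries with $\delta$ much smaller than $\varepsilon$.

### A cyclic system

For (1), move the given point along its orbit until it lies outside the boxes. Take a closed $\delta$-itinerary with this point as its ordinary station $P_0$.

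For (2), take an itinerary $P_0,\dots,P_{n-1}$ from the origin to the target. Its first station is an ordinary station on the periodic orbit, or an exit station in $W^u_{loc}(\sigma)$ on the given side. Choose its last station symmetrically.

Near $P_0$, the origin contains a graph $a_0=\psi(b_0)$. Near $P_{n-1}$, the target contains a graph $b_{n-1}=\psi'(a_{n-1})$. Both functions vanish at zero together with their derivatives. They are independent of $t$, because the supports avoid the periodic orbits involved and the relevant local manifolds of the singularities. Take $\varepsilon$ so small that both are $\kappa$-Lipschitz on the $10\varepsilon$-ball, and extend them by retraction. Close the system by the artificial equation
$$(b_{n-1},a_0)=(\psi'(a_{n-1}),\psi(b_0)).$$

In both cases we have a cyclic system with steps $0,\dots,n-1$. It suffices to find a small solution with positive heights and small $t$. We are free to remove loops that do not contain $P_0$.

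### Schemes

Call a singular step *low* if its reference height is at most $20\varepsilon$. A *scheme* is a family of disjoint intervals $[i,j]\subset\{0,\dots,n-1\}$, with $i\le j$, such that $e_i$ and $e_j$ are low steps at the same singularity.

For each interval, delete the stations $P_{i+1},\dots,P_j$. Replace the steps $i,\dots,j$ by one constant equation, which gives $b_i$ its value in $G_i^0$ and gives $a_{j+1}$ its value in $G_j^0$. Call this equation a *break*.

For $|t|\le\varepsilon$, the zero sequence solves the reduced system with errors at most $3\varepsilon$, by (G1) and (G3). Its solution therefore satisfies $|v|\le9\varepsilon$. In particular, steps that are not low have positive height.

One end of each break lies on a height gate. Call the uncentred $z$-coordinate of the solution there the *defect* of the break. The adjacent step is regular, so the defect obeys (5). Let $D$ be the largest absolute value of a defect, with $D=0$ if there are no breaks.

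Call a pair (scheme, $t$) *feasible* if all unbroken singular steps have height $\ge0$ and
$$|t|+2D\le\varepsilon .$$

A feasible pair exists. Indeed, solve the original system at $t=0$, and make each step with $h_j\le0$ into a break $[j,j]$. By (G3), this does not change the solution. The resulting defects tend to zero with $\delta$.

### An extremal scheme

Among schemes admitting a feasible parameter, choose one that minimises the number of remaining stations plus the number of unbroken singular steps. It has two properties at each of its feasible parameters.

*(a) Every unbroken height is positive.* A step of height zero is low. It could be made into a break without changing the solution or $D$, contrary to minimality.

*(b) Different breaks occur at different singularities.* Suppose that $[i,j]$ and $[i',j']$, with $j<i'$, occur at the same singularity. Replace them, and all intervals between them, by $[i,j']$. Because the equations of breaks are constant, the restriction of the old solution solves the new system. The new defect is one of the two old ones. The new pair is feasible, contrary to minimality.

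The feasible parameters of this scheme form a compact set. Choose one, $t$, that minimises $D$.

*(c) We have $D=0$.* Suppose $D>0$. By (b), we can define a vector $\mathbf z$ whose $\sigma$-entry is the defect at $\sigma$, or zero if there is no break there. Put $t'=t-\xi\mathbf z$ with $\xi>0$ small. Then $|t'-t|=\xi D$, and (5) gives
$$D'\le(1-\xi)D+\xi D/10=D-0.9\,\xi D .$$
Hence $|t'|+2D'\le|t|+2D$. By (a), the unbroken heights remain positive. So $t'$ is feasible and has smaller defect, a contradiction.

### Opening the breaks

Replace each break by the singular cross map between its two end stations. By (c), these new steps have height zero, so the present solution also solves the new system.

For each former break, at a singularity $\sigma$ and with side $\zeta$, add $\zeta\xi$ to $t_\sigma$. By (b), these prescriptions do not conflict. By (5), each new height becomes at least $0.9\,\xi$. For small $\xi>0$, all other heights remain positive.

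We obtain a solution with positive heights, $|v|\le10\varepsilon$ and $|t|\le2\varepsilon$. In case (1) it is a periodic orbit passing near $P_0$. In case (2) it is an orbit from the origin to the target. The fields $Z_\sigma$ are smooth and independent of $\varepsilon$, so $X_t\to X$ in $C^r$ as $\varepsilon\to0$. ∎

## 5. Aperiodic classes can be destroyed

In this section, suppose that $C$ contains no periodic orbit. For a solution with nonnegative heights, put $\ell_j=\log_2(1/h_j)\in[0,\infty]$ at singular steps, and $\ell_j=0$ at regular steps.

**Lemma 6.** For every $L$ there are $n_0$ and $\delta>0$ with the following property. Along any $\delta$-itinerary, a solution with $|v|\le\delta$ and nonnegative heights satisfies $\sum\ell_j>Ln_0$ over any $n_0$ consecutive steps.

The proof is a version of the Katok–Liao closing argument; compare [SGW, PYY1].

*Proof.* Suppose not. By compactness, for every $n$ there is an exact itinerary of $n$ steps whose heights satisfy $\sum\ell(e_j)\le Ln$. A limit of their empirical measures is a shift-invariant probability $\mu$ on exact bi-infinite itineraries, with $\int\ell(e_0)\,d\mu\le L$.

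By Birkhoff's theorem, $\ell(e_j)/|j|\to0$ almost surely. So for some $c>0$, the set $\mathcal A$ of itineraries with
$$h(e_j)\ge c\,2^{-|j|}\quad\text{for all singular }e_j$$
has positive measure. By Poincaré recurrence, there are $e\in\mathcal A$ and arbitrarily large $n$ such that the $n$-th shift of $e$ lies in $\mathcal A$ and $P_n$ is arbitrarily close to $P_0$.

Let $\mathbf e=e_0\cdots e_{n-1}$. At $t=0$, consider the three itineraries
$$\cdots\mathbf e\,\mathbf e\,\mathbf e\cdots,\qquad \cdots e_{-2}e_{-1}\,\mathbf e\,\mathbf e\cdots,\qquad \cdots\mathbf e\,\mathbf e\,e_ne_{n+1}\cdots,$$
using the initial station of each step. In each itinerary, let $J$ be the set of indices where a copy of $\mathbf e$ begins or ends.

The reference heights are at least $(c/2)\,2^{-\operatorname{dist}(j,J)}$. The zero sequence has errors only at steps ending in $J$, and these errors are $o(1)$ as $P_n\to P_0$. Lemma 4 gives solutions with
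$$|v_j|\le o(1)\,2^{-\operatorname{dist}(j,J)}.$$
All their heights are therefore positive.

The first solution is a periodic orbit $\gamma$, by uniqueness. By the decay estimate in Lemma 4, the second is an orbit from $C$ to $\gamma$, and the third is an orbit from $\gamma$ to $C$. Hence $\gamma\subset C$, a contradiction. ∎

**Proposition 7.** Let $\sigma\in C$ be Lorenz-like, and vary only $t=t_\sigma$. For Lebesgue almost every $t$ near zero, the class of $\sigma$ for $X_t$ is $\{\sigma\}$.

An analogous measure-zero phenomenon for Cherry flows is due to Boyd [B].

*Proof.* Fix finite nets in the spaces of stations and steps. Choose them so fine that, for small $\delta$, rounding a $\delta$-itinerary to the nets gives a $\delta_0$-itinerary in which the orbits of Lemma 5 still have $|v_j|\le\rho$. Rounding does not change their heights. Let $N$ be the number of rounded triples $(P_j,e_j,P_{j+1})$.

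Let $L$ be a large integer, to be chosen in terms of $N,K,\nu$ only. Take $n_0$ and $\delta$ from Lemma 6 applied to $L+1$.

Let $\mathcal T$ be the set of parameters in a small interval around zero for which the class of $\sigma$ is not $\{\sigma\}$. By upper semicontinuity, this class lies close to $C$. It contains a regular orbit in the unstable manifold of each of its singularities.

For $t\in\mathcal T$, start at a point of this class where $W^u_{loc}(\sigma,X_t)$ meets the height gate, and follow its forward orbit. If that orbit converges to a singularity, continue along an unstable orbit in the class. Lemma 5 gives a solution $(v_j)_{j\ge0}$ with nonnegative heights. At the initial station it has $x=0$ and $z=0$.

Put $m_j=\lfloor\min(\ell_j,Ln_0)\rfloor$. For $n$ a multiple of $n_0$, Lemma 6 gives
$$\sum_{j<n}m_j\ge Ln.\tag{6}$$
Assign to $t$ the word consisting of its first $n$ rounded triples and the integers $m_0,\dots,m_{n-1}$.

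Suppose $t\ne t'$ have the same word. Write
$$\Delta=|t-t'|,\qquad\alpha_j=|a_j-a_j'|,\qquad\beta_j=|b_j-b_j'|.$$
At the initial station, $\alpha_0=0$ and the two $z$-coordinates agree. By (G2), $\Delta\le\kappa(\beta_1+\Delta)$, so $\beta_1\ge99\Delta$. By (G1), $\alpha_1\le\kappa\beta_1+2\Delta\le\beta_1$.

We claim that $\beta_j\ge\max(\alpha_j,99\Delta)$ for all $j\ge1$. If this holds at $j$, then (G1) gives
$$\max(\beta_j,\alpha_{j+1})\le\kappa\max(\beta_j,\beta_{j+1})+\tfrac2{99}\beta_j .$$
This forces $\beta_{j+1}\ge\beta_j$, and then $\alpha_{j+1}\le\beta_{j+1}$. The claim follows.

We may assume $K\ge1$. Using (4) at singular steps, we obtain $\beta_j\le2K\,2^{-\nu m_j}\beta_{j+1}$ for all $1\le j<n$. Step $0$ is regular, so $m_0=0$. Since $\beta_n\le2\rho$,
$$|t-t'|\le2\rho\,(2K)^n\,2^{-\nu\sum_{j<n}m_j}.$$

Sum this bound over all words, using (6) on half of the exponent. The outer measure of $\mathcal T$ is at most
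$$2\rho\left(\frac{2KN\,2^{-\nu L/2}}{1-2^{-\nu/2}}\right)^{n}.$$
Choose $L$ so that the bracket is less than one, and let $n\to\infty$. ∎

## 6. Proof of Theorem B

The following three properties hold on a residual subset of $\mathfrak X^r$.

* **(R1)** For each hyperbolic singularity, the class of its continuation varies continuously at $X$.
* **(R2)** The closure of the set of hyperbolic periodic points varies continuously at $X$.
* **(R3)** If the continuations of an origin and a target have a transverse intersection for fields arbitrarily close to $X$, then they have one for $X$.

The first two follow from semicontinuity. For the third, having a transverse intersection is an open condition, and we remove its boundary. This is done on countably many open sets on which the continuations of the critical elements and their sides are defined.

Fix such an $X$, and a multi-singular hyperbolic class $C$ that contains a singularity and is not reduced to it.

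**Step 1: $C$ contains a periodic orbit $p$.** Otherwise Proposition 7, applied to $X$ or $-X$, contradicts (R1).

**Step 2: every origin meets every target transversely.** Their dimensions are $u+1$ and $s+1$, which sum to $\dim M+1$. An intersection provided by Theorem A can therefore be made transverse by a further $C^r$-small perturbation in a flow box. Now apply (R3). In particular, all periodic orbits in $C$ are homoclinically related.

**Step 3: $C$ is isolated.** Otherwise there are distinct classes converging in the Hausdorff topology to a chain transitive set that meets $C$, and hence lies in $C$. All but finitely many of them are nonsingular, and thus hyperbolic. They contain periodic orbits $\gamma_n\not\subset C$, which we may assume converge to a set $\Gamma\subset C$.

If $\Gamma$ has no singularity, it is hyperbolic. Infinitely many $\gamma_n$ are then homoclinically related, which is impossible.

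So $\Gamma$ contains a singularity. Code $\gamma_n$ by Lemma 5, with $\delta\to0$, as a periodic solution indexed by $\mathbb Z$. Its least height $\eta_n$ tends to zero. Number the steps so that this height occurs at step $0$. After taking a subsequence and possibly reversing time, step $0$ uses a fixed side of a fixed Lorenz-like singularity $\sigma$. The entrance points accumulate on that side, so it meets $C$ and is a target.

*An orbit from $\gamma_n$ to $\sigma$.* Replace $G_0$ by the constant $G_0^0$. The old solution has a single error, of size at most $\kappa\eta_n$. By Lemma 4, it moves by at most $3\kappa\eta_n$, so the heights at negative indices stay positive. The part $j\le0$ of the new solution is an orbit that is backward asymptotic to $\gamma_n$ and ends in $W^s_{loc}(\sigma)$.

*An orbit from $p$ to $\gamma_n$.* By Step 2, some orbit in $W^u(p)$ lies in the chosen side. It belongs to $C$, and meets the side gate at a station $Q$ with $w=0$. The closure of its past has no singularity. Its past thus has an exact itinerary whose heights are bounded below by some $c>0$, independent of $n$.

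Use this itinerary for the steps $j<0$, and that of $\gamma_n$ for the steps $j\ge1$. Join them by the singular cross map from $Q$ to $P_1$. Take $v_j=0$ for $j\le0$, and the coordinates of $\gamma_n$ for $j\ge1$.

The only error occurs at step $0$, and by (G3) it is at most $2\kappa\eta_n$. The true solution lies within $6\kappa\eta_n$, so all its heights are positive for large $n$. By Lemma 4, it is an orbit from $p$ to $\gamma_n$.

These two orbits show that $\gamma_n\subset C$, a contradiction.

**Step 4: $C$ is the homoclinic class of $p$.** The periodic orbits given by Theorem A can be made hyperbolic by a further small perturbation. By (R2), every regular point of $C$ is then accumulated by periodic orbits of $X$. These lie in $C$ by Step 3, and are homoclinically related to $p$ by Step 2. Regular points are dense in $C$, so $C$ is the homoclinic class of $p$.

**Global statements.** For generic $X\in\mathcal M^r$, every class is isolated. For a class reduced to a hyperbolic singularity, this follows from local maximality. Compactness of the chain recurrent set gives (1).

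For (2), let $\#(Y)$ be the number of classes of $Y\in\mathcal M^r$. Each class contains a hyperbolic critical element. Critical elements in different classes remain so under perturbation, by Conley's theory. Thus $\#$ is lower semicontinuous.

The closed sets $\{\#\le m\}$ cover a residual set, so the union of their interiors is dense. On each interior, $\#$ is bounded and lower semicontinuous, hence locally constant on an open dense subset.

Take a generic $X$ at which $\#$ is locally constant. Choose one critical element in each class, periodic whenever possible. Their continuations account for all classes of nearby fields. A class reduced to a hyperbolic singularity remains so. This proves (2). ∎

## 7. Proof of Theorem C

We realise the period-doubling limit by an expanding map with a hole whose endpoints come from singularities.

### The subshift

Order $\{0,1\}^{\mathbb N}$ as in kneading theory: at the first difference use $0<1$, reversed if the common prefix has an odd number of ones.

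Let $A_0=1$ and $A_{n+1}=A_n\hat A_n$, where the hat flips the last letter. Each $A_n$ has an odd number of ones. The limit $\omega$ is the Feigenbaum kneading sequence. It is classical [CE] that $\omega$ is not eventually periodic, and that all shifts of $\omega$ and of each $A_n^\infty$ are $\preceq\omega$. Let
$$\Sigma=\{\xi:\text{every shift of }\xi,\text{ including }\xi,\text{ is}\preceq\omega\}.$$

If $A_n\xi'\in\Sigma$, then $\xi'$ lies between the $2^n$-th shift of $\omega$ and $\omega$. It therefore begins with $\hat A_n$ or $A_n$. Applying this at levels $n$ and $n+1$ gives a rule: every occurrence of $A_n$ is followed by another, at distance $2^n$ or $2^{n+1}$.

This rule involves only words of bounded length, so it also holds along sufficiently fine pseudo-orbits. For fixed $n$ and large $m$, the word $A_m$ does not occur in $A_n^\infty$. Hence $A_n^\infty$ is not chain attainable from $A_m^\infty$. These periodic sequences thus lie in infinitely many classes of $\Sigma$.

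### The interval map

For $c\in[1,2]$, define contractions of $[-2,2]$ by
$$q_1(y)=1+\frac{\max(c-y,0)^2}{100},\qquad q_0=-q_1 .$$
The map $\pi_c(\xi)=\lim_nq_{\xi_0}\circ\cdots\circ q_{\xi_n}(0)$ is continuous in $(c,\xi)$ and nondecreasing in $\xi$. Since $\pi_c(\omega)\in[1,1.16]$, we can fix $c$ with $\pi_c(\omega)=c$. Put
$$f(y)=c-10\sqrt{|y|-1},\qquad1\le|y|\le2.$$

We have $f(q_i(y))=\min(y,c)$, and the signs of an orbit recover its symbols. Hence $\pi_c$ conjugates the shift on $\Sigma$ to $f$ on $\pi_c(\Sigma)$.

Conversely, a point $y\le c$ with an infinite forward orbit equals $\pi_c(\xi)$, where $\xi$ is its sign sequence. If some shift of $\xi$ exceeded $\omega$, the corresponding iterate would equal $c$, by monotonicity. Its sign sequence would then be $\omega$, a contradiction. Thus $y\in\pi_c(\Sigma)$.

### The flow

Take a flow box $(-1,1)\times(-10,10)\times[0,1]$, with horizontal coordinates $(x,y)$ and the vertical unit field. Take two copies, labelled $\pm$, of $(-1,1)^3$ with
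$$\dot x=-3x,\qquad\dot z=-z,\qquad\dot w=2w .$$
Attach each cube to the flow box along two open rectangles:

* Glue $\{z=1,\ |w|<1/2\}$ to the top by $(x,w)\mapsto(x,\pm(1+w))$.
* Glue $\{w=1,\ |z|<1/2\}$ to the bottom by $(x,z)\mapsto(\pm\frac12+\frac x{100},\ c-10z)$.

Discard the unglued boundary, and use flow collars at the seams. This gives a smooth field $X$ on an open three-manifold. For $0<w=|y|-1<1/4$, its return map is
$$(x,y)\mapsto\Big(\pm\tfrac12+\tfrac1{100}xw^{3/2},\ f(y)\Big).$$

Let $\Lambda$ be the set of points whose orbits are defined for all time. In the flow box, such orbits have $|x|\le0.51$ and $y\in\pi_c(\Sigma)$. They enter the cubes with $0\le w\le0.16$ and leave with $0\le z\le0.4$. Hence $\Lambda$ is compact.

The line field $E=\mathbb R\partial_x$ is invariant. During time $\tau$ in a cube, it is contracted by $e^{-3\tau}$. In the quotient by $E$, lengths are multiplied by at least $e^{-\tau}$ and areas by $e^\tau$. Over $\Lambda$, the two seams together multiply $E$ by $1/100$, quotient lengths by at least $1/10$, and quotient areas by $5$.

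So $E$ has an invariant dominating complement $E^{cu}$, on which area is expanded. It contains $X$, because $X$ is bounded along backward orbits. Passing to the quotient by $X$ gives (H1) and (H2). Property (H3) is immediate. Thus $\Lambda$ is multi-singular hyperbolic.

The orbit of $\pi_c(A_n^\infty)$ avoids $\pm1$, because $f(\pm1)=c$ is not eventually periodic. By contraction in $x$, it lifts to a periodic orbit of $X$.

A fine pseudo-orbit in $\Lambda$ induces a fine pseudo-orbit of $f$ on $\pi_c(\Sigma)$. A passage through a singularity corresponds to $f(\pm1)=c$. Hence the flow on $\Lambda$ has infinitely many classes.

### Closing up the manifold

We use a Lyapunov function in the manner of Wilson and Yorke [WY]. Let $M$ be the double of a compact smooth neighbourhood of $\Lambda$, and extend $X$ smoothly to $M$. Let $Q$ be a compact neighbourhood of $\Lambda$ inside the original copy, and let $\psi\ge0$ be smooth with zero set $Q$. For large $k$, the functions
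$$F_\pm(p)=\int_0^\infty e^{-k\tau}\psi(\varphi_{\pm\tau}p)\,d\tau$$
are $C^1$. Their difference $F=F_+-F_-$ vanishes on $\Lambda$, and on $Q\setminus\Lambda$ we have
$$XF=k(F_++F_-)>0 .$$

Choose a smooth cutoff $0\le\chi\le1$, supported in $Q$ and equal to $1$ near $\Lambda$. After a $C^1$-small change away from $\Lambda$, the function $F$ is smooth and Morse near the support of $1-\chi$, and still satisfies $XF>0$ on $Q\setminus\Lambda$. Put
$$Y=\chi X+(1-\chi)\nabla F .$$

This field is $C^\infty$. We have $YF>0$ except on $\Lambda$ and at finitely many hyperbolic singularities. Since $F$ takes finitely many values on this exceptional set, that set contains the chain recurrent set of $Y$.

Classes of flows are connected and internally chain transitive. The classes of $Y$ are therefore these singularities and the classes of the flow on $\Lambda$. So $Y\in\mathcal M^\infty$, and it has infinitely many classes. ∎
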